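# Lipschitz spaces over infinite-dimensional Banach spaces are classified by density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for infinite-dimensional real Banach spaces $X$ and $Y$, the spaces $\mathrm{Lip}_0(X)$ and $\mathrm{Lip}_0(Y)$ are isomorphic if and only if $X$ and $Y$ have the same density. The same space is obtained from every net in $X$, which answers a question of Candido, Cúth and Doucha. Moreover, the dual of every Banach space of density at most that of $X$ is isometric to a 1-complemented subspace of $\mathrm{Lip}_0(X)$. In particular, $\mathrm{Lip}_0(\ell_2)$ fails the approximation property. We also show that the Lipschitz-free space over $\ell_2$ has no finite cotype.

## 1. Introduction

All scalars are real. For a metric space $M$, let $\mathrm{Lip}(M)$ be the space of Lipschitz functions on $M$, with the Lipschitz constant $\|f\|_L$ as seminorm. We identify the Banach space $\mathrm{Lip}_0(M)$ with $\mathrm{Lip}(M)$ modulo constants. It is the dual of the Lipschitz-free space $\mathcal F(M)$, the closed span of the functionals $f\mapsto f(x)-f(y)$. We write $\simeq$ for linear isomorphism, $\operatorname{dens}$ for density character, and $B(x,r)$ for an open ball.

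### The problems and the best previous results

**Dependence on the space.** Candido, Cúth and Doucha [5] proved that $\mathrm{Lip}_0(L_p)\simeq\mathrm{Lip}_0(\ell_p)$ for $1\le p<\infty$. Candido and Guzmán [6] showed that for an infinite-dimensional $\mathcal L_p$-space $X$, the isomorphism class of $\mathrm{Lip}_0(X)$ depends only on $p$ and $\operatorname{dens}X$. They pointed out that no two infinite-dimensional Banach spaces of equal density were known to have non-isomorphic Lipschitz spaces. The preduals do depend on the space: Cúth and Kalenda [8] recently proved that $\mathcal F(Y)\simeq\mathcal F(\ell_2)$, for infinite-dimensional $Y$, forces $Y\simeq\ell_2$.

**Nets.** Question 3 of [5] asks whether $\mathrm{Lip}_0(N)\simeq\mathrm{Lip}_0(X)$ for every net $N$ in a Banach space $X$. That paper proves it for finite-dimensional $X$. Aliaga and Medina [2] proved that $\mathrm{Lip}_0(X)$ embeds complementably in $\mathrm{Lip}_0(N)$. They asked for the converse [2, Question 1], noting that it was not known for any infinite-dimensional $X$. They also showed that if $X$ has a finite-dimensional decomposition, then $\mathrm{Lip}_0(X)\simeq\mathrm{Lip}_0(K)$ for some compact convex $K\subset X$.

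**The approximation property.** To my knowledge, it was open whether $\mathrm{Lip}_0(\ell_2)$ has this property. Hájek and Russo [10] ruled out a natural route to a negative answer: the quadratic polynomials are not complemented in $\mathrm{Lip}_0(B_{\ell_2})$.

**Cotype.** Bourgain [4] proved that $\mathcal F(\ell_1)$ has no finite cotype and raised the Euclidean question, for the plane; see [3]. I know of no earlier answer even for $\mathcal F(\ell_2)$. By contrast, Cheng and Liu [7] proved that the free space over every snowflaked metric space has finite cotype.

### New results

Call a subset $M$ of an infinite-dimensional normed space $X$ **large** if one of the following holds:

* **(a)** $\sup_{x\in X}\operatorname{dist}(x,M)<\infty$;
* **(b)** $M$ is convex and its linear span is infinite-dimensional.

Thus $X$, every net in $X$, and every infinite-dimensional compact convex set are large.

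Let $(G_n)$ be a sequence of finite-dimensional spaces that is dense for the Banach–Mazur distance in each dimension, with every term repeated infinitely often. For an infinite cardinal $\kappa$, put
$$U_\kappa=\Big(\bigoplus_{(\alpha,n)\in\kappa\times\mathbb N}G_n\Big)_{\ell_\infty}.$$
The space $U_{\aleph_0}$ is Johnson's universal conjugate space [11].

**Theorem A.** *If $M$ is large and $\kappa=\operatorname{dens}M$, then $\mathrm{Lip}_0(M)\simeq U_\kappa$. For large sets $M,M'$ in arbitrary normed spaces,*
$$\mathrm{Lip}_0(M)\simeq\mathrm{Lip}_0(M')\iff\operatorname{dens}M=\operatorname{dens}M'.$$

For example,
$$\mathrm{Lip}_0(\ell_1)\simeq\mathrm{Lip}_0(\ell_2)\simeq\mathrm{Lip}_0(c_0)\simeq\mathrm{Lip}_0(K)$$
for every infinite-dimensional compact convex subset $K$ of a Banach space. A net in an infinite-dimensional space has the same density as the space. Hence Theorem A, with the known finite-dimensional case, answers [5, Question 3] and [2, Question 1] affirmatively for every Banach space.

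**Theorem B.** *Let $M$ be large and let $Y$ be a Banach space with $\operatorname{dens}Y\le\operatorname{dens}M$. Then $Y^*$ is isometric to a 1-complemented subspace of $\mathrm{Lip}_0(M)$. In particular, $\mathrm{Lip}_0(M)$ fails the approximation property.*

**Theorem C.** *Let $M$ be large and $\varepsilon>0$. Every finite-dimensional normed space is $(1+\varepsilon)$-isomorphic to a $(1+\varepsilon)$-complemented subspace of $\mathcal F(M)$. Consequently, $\mathcal F(M)$ has no finite cotype, and every finite metric space embeds with distortion at most $1+\varepsilon$ in the Wasserstein-1 space over $M$.*

### Method and credit

We follow the scheme by which Leung [12] proved that $\ell^{p,\infty}\simeq L^{p,\infty}[0,1]\simeq L^{p,\infty}[0,\infty)$:

1. Use a generalized limit to complement the space in an $\ell_\infty$-sum of finite-dimensional spaces.
2. Embed that sum complementably in the target, using widely separated scales and averaging.
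3. Apply Pełczyński's decomposition method.

Step 1 for general dual spaces is due to Johnson [11], and a version for Lipschitz spaces appears in [5].

The new ingredient is that step 2 works for *arbitrary* finite-dimensional spaces, whatever the geometry of $X$. We store the coordinates of a vector $u\in E\subset\ell_\infty^N$ as slopes in almost the same direction, at many separated scales. Small tilts of this direction record the linear equations defining $E$. If the slopes of a Lipschitz function violated these equations on average, its gradient would drift in a transverse direction from scale to scale. Since the gradient is bounded, averaging over the scales nearly projects onto $E$.

The nested oscillations are a form of the laminate construction from the calculus of variations (see [13]). Identity (2) below is the elementary case of the Murat–Tartar div–curl argument [14]. We prove everything we need about both.

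## 2. Nested oscillations

Let $F$ be a finite-dimensional subspace of a normed space $X$, equipped with a Lebesgue measure. For $\xi\in X^*$, write $\bar\xi=\xi|_F$. A probability density $\rho\in C_c^\infty(F)$ defines an averaged derivative
$$A_\rho f=\int_F D(f|_F)\,\rho=-\int_F f\,D\rho\ \in F^*,\qquad f\in\mathrm{Lip}(X). \tag{1}$$
Clearly $\|A_\rho f\|\le\|f\|_L$.

**Lemma 1.** *Let $\xi_1,\dots,\xi_n\in X^*$ have nonzero restrictions to $F$, and let $\delta>0$. There are bounded Lipschitz functions $f_1,\dots,f_n$ on $X$ and probability densities $\rho_0,\dots,\rho_n\in C_c^\infty(F)$ such that, with $A_k=A_{\rho_k}$:*

**(i)** *For every $a\in\mathbb R^n$,*
$$\Big\|\sum_{j=1}^n a_jf_j\Big\|_L\le(1+\delta)\max_{k\le n}\Big\|\sum_{j=1}^k a_j\xi_j\Big\|.$$

**(ii)** *$A_kf_j=\bar\xi_j$ if $j\le k$, and $\|A_kf_j\|\le\delta$ if $j>k$.*

**(iii)** *For every $f\in\mathrm{Lip}(X)$ and $1\le k\le n$,*
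$$\operatorname{dist}\big(A_kf-A_{k-1}f,\ \mathbb R\bar\xi_k\big)\le\delta\|f\|_L.$$

*Proof.* Put $\eta=\delta/4$. Choose smooth 1-periodic functions $s,\chi,h$ on $\mathbb R$ such that

* $-\eta\le s\le1$ and $\int_0^1s=0$;
* $0\le\chi\le1$, and $s=1$ on $\operatorname{supp}\chi$;
* $h\ge0$, $\int_0^1h=1$, and $\chi=1$ on $\operatorname{supp}h$.

To do this, first choose $s$ equal to 1 on a short interval, then choose $\chi$, and then $h$. Let $S$ and $H$ be primitives of $s$ and $h-1$. Both are periodic, hence bounded.

Start with $c_0=1$ and any probability density $\rho_0\in C_c^\infty(F)$. We choose large numbers $\lambda_1,\dots,\lambda_n$ successively. Write $t_k(x)=\lambda_k\xi_k(x)$ and set
$$c_k=c_{k-1}\chi(t_k),\qquad f_k=\lambda_k^{-1}c_{k-1}S(t_k)\qquad\text{on }X,$$
$$m_k=\int_F\rho_{k-1}h(t_k),\qquad\rho_k=m_k^{-1}\rho_{k-1}h(t_k)\qquad\text{on }F.$$

*Choice of $\lambda_k$.* The implied constants below may depend on the earlier choices, but not on $\lambda_k$ or $f$.

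Fix $w\in F$ with $\xi_k(w)=1$. Put $\rho=\rho_{k-1}$ and $g=\lambda_k^{-1}H(t_k)$. Then
$$\|g\|_\infty=O(\lambda_k^{-1}),\qquad\partial_wg=h(t_k)-1,\qquad\partial_vg=0\quad(v\in F\cap\ker\xi_k).$$
Hence $m_k-1=-\int_F g\,\partial_w\rho=O(\lambda_k^{-1})$, so $\rho_k$ is well defined for large $\lambda_k$.

For $v\in F\cap\ker\xi_k$ and smooth $f$ on $F$, integrating by parts first in direction $w$ and then in direction $v$ gives
$$\int_F\rho\,\partial_vf\,\partial_wg=\int_Fg\,\big(\partial_v\rho\,\partial_wf-\partial_w\rho\,\partial_vf\big). \tag{2}$$
By mollification, (2) holds for all Lipschitz $f$. Its left side is $(m_kA_kf-A_{k-1}f)(v)$, and its right side is $O(\lambda_k^{-1})\|v\|\|f\|_L$.

Thus the restriction of $A_kf-A_{k-1}f$ to $F\cap\ker\xi_k$ has norm $O(\lambda_k^{-1})\|f\|_L$. By Hahn–Banach, this norm is the distance in (iii). So (iii) holds for large $\lambda_k$.

Since $\|f_k\|_\infty=O(\lambda_k^{-1})$, formula (1) gives $\|A_lf_k\|\le\delta$ for all $l<k$ when $\lambda_k$ is large. This is the second half of (ii).

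Finally,
$$Df_k=\theta_k\xi_k+\lambda_k^{-1}S(t_k)Dc_{k-1},\qquad\text{where }\theta_k=c_{k-1}s(t_k). \tag{3}$$
The derivative $Dc_{k-1}$ is bounded on $X$. We also take $\lambda_k$ so large that the second term of $Df_k$ has norm at most $\eta\|\xi_k\|/n$ everywhere.

*First half of (ii).* Let $j\le k$. Wherever $\rho_k\ne0$, we have $\chi(t_l)=s(t_l)=1$ for all $l\le k$. At such a point $c_{j-1}$ attains its maximum value 1, so $Dc_{j-1}=0$. By (3), $Df_j=\xi_j$ there. Hence $A_kf_j=\bar\xi_j$.

*Proof of (i).* Put $\sigma_k=\sum_{j\le k}a_j\xi_j$ and assume $\max_k\|\sigma_k\|\le1$. Then $|a_k|\|\xi_k\|\le2$. So the second terms in (3) contribute at most $2\eta$ to the norm of $\sum_k a_kDf_k$.

Fix $x\in X$ at which some $\theta_k$ is nonzero, and let $l$ be the last such index. Then $c_{l-1}(x)\ne0$, so for $j<l$ we have $s(t_j(x))=1$ and $\theta_j(x)=c_{j-1}(x)$. Also $\theta_l(x)\le c_{l-1}(x)$. Therefore, at $x$,
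$$1\ge\theta_1\ge\dots\ge\theta_l\ge-\eta.$$
Summation by parts gives
$$\Big\|\sum_k\theta_ka_k\xi_k\Big\|=\Big\|\sum_{k<l}(\theta_k-\theta_{k+1})\sigma_k+\theta_l\sigma_l\Big\|\le\theta_1-\theta_l+|\theta_l|\le1+2\eta.$$
So the derivative of the smooth function $\sum_k a_kf_k$ has norm at most $1+4\eta=1+\delta$ everywhere. ∎

## 3. Embedding one finite-dimensional space

**Proposition 2.** *Let $E\subset\ell_\infty^N$ be a subspace of codimension $d$, let $X$ be a normed space with $\dim X\ge d+1$, and let $\varepsilon>0$. There are a finite set $Z\subset B(0,\frac12)\subset X$ and linear maps*
$$T:E\to\mathrm{Lip}(X),\qquad P:\mathrm{Lip}(Z)\to E$$
*such that every $Tu$ vanishes outside $B(0,1)$, and*
$$\|Tu\|_L\le\|u\|,\qquad\|Pg\|\le\|g\|_L,\qquad\|P(Tu|_Z)-u\|\le\varepsilon\|u\|.$$
*If $X$ is infinite-dimensional, the conclusion holds for every finite-dimensional normed space $E$.*

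*Proof.* The last sentence follows from the rest, because every finite-dimensional space embeds in some $\ell_\infty^N$ with distortion arbitrarily close to 1. It suffices to assume $\varepsilon<\frac12$ and to obtain the error $29\varepsilon$ in place of $\varepsilon$. Vectors in $\mathbb R^N$ carry the supremum norm.

**Step 1: encoding the equations of $E$.** Choose a $d$-dimensional subspace $V\subset X^*$ and a norm-one functional $e\notin V$. Choose a linear map
$$\beta:\mathbb R^N\to V,\qquad\beta u=\sum_{i=1}^Nu_ib_i,$$
with kernel $E$. After multiplying $\beta$ by a small positive number, we have $\sum_i\|b_i\|\le\varepsilon$.

Choose a finite-dimensional $F\subset X$ such that
$$\|\xi\|\le(1+\varepsilon)\|\bar\xi\|\qquad(\xi\in V+\mathbb Re).$$
Restriction to $F$ is injective on $V+\mathbb Re$. Hence the seminorm $u\mapsto\operatorname{dist}(\overline{\beta u},\mathbb R\bar e)$ has kernel exactly $E$. Fix any linear projection $\Pi$ of $\mathbb R^N$ onto $E$. Since all norms on $\mathbb R^N/E$ are equivalent, there is $K<\infty$ with
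$$\|u-\Pi u\|\le K\operatorname{dist}(\overline{\beta u},\mathbb R\bar e)\qquad(u\in\mathbb R^N). \tag{4}$$

Now choose a positive integer $m\ge K/\varepsilon$, and put $n=3Nm$ and $\delta=\varepsilon/n$. Let $(\xi_k)_{k=1}^n$ consist of $m$ consecutive copies of the block
$$e,\ e+b_1,\ e,\quad e,\ e+b_2,\ e,\quad\dots,\quad e,\ e+b_N,\ e.$$
Apply Lemma 1 to this sequence, $F$ and $\delta$.

**Step 2: the embedding.** For $u\in E$, let $(a_k(u))_{k=1}^n$ consist of $m$ copies of
$$-u_1,\ 2u_1,\ -u_1,\quad\dots,\quad-u_N,\ 2u_N,\ -u_N,$$
and set $T_0u=\sum_ka_k(u)f_k$.

In the sum $\sum_k a_k(u)\xi_k$, the $i$-th triple of each block contributes $2u_ib_i$. Each complete block therefore contributes $2\beta u=0$. So every partial sum has the form $\alpha e+2\sum_{i\le l}u_ib_i$ with $|\alpha|\le\|u\|$ and $0\le l\le N$. By Lemma 1(i),
$$\|T_0u\|_L\le(1+\delta)(1+2\varepsilon)\|u\|\le(1+4\varepsilon)\|u\|. \tag{5}$$

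**Step 3: averaging over scales.** Choose $w_k\in F$ with
$$\xi_k(w_k)=1,\qquad\|w_k\|=\|\bar\xi_k\|^{-1}\le\frac{1+\varepsilon}{1-\varepsilon}\le1+4\varepsilon\le3.$$
For $f\in\mathrm{Lip}(X)$, define $p_k(f)=(A_kf-A_{k-1}f)(w_k)$.

By Lemma 1(iii), $A_kf-A_{k-1}f$ lies within $\delta\|f\|_L$ of some $t\bar\xi_k$. Evaluating at $w_k$ shows that $|p_k(f)-t|\,\|\bar\xi_k\|\le\delta\|f\|_L$. Hence
$$\|A_kf-A_{k-1}f-p_k(f)\bar\xi_k\|\le2\delta\|f\|_L.$$
Summing over $k$ and telescoping, we obtain
$$\Big\|\sum_{k=1}^np_k(f)\bar\xi_k\Big\|\le\|A_nf-A_0f\|+2n\delta\|f\|_L\le4\|f\|_L. \tag{6}$$

Let $J_i$ be the set of the $m$ indices lying in the middle of the $i$-th triple of a block. Define $Qf\in\mathbb R^N$ by
$$(Qf)_i=\frac1{2m}\sum_{k\in J_i}p_k(f).$$
Since $|p_k(f)|\le2\|w_k\|\|f\|_L$, we have $\|Qf\|\le(1+4\varepsilon)\|f\|_L$.

By the choice of the $\xi_k$,
$$\sum_{k=1}^np_k(f)\xi_k\in2m\,\beta Qf+\mathbb Re.$$
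Combining this with (4) and (6) gives the central estimate:
$$\|Qf-\Pi Qf\|\le\frac{2K}{m}\|f\|_L\le2\varepsilon\|f\|_L\qquad\text{for all }f\in\mathrm{Lip}(X). \tag{7}$$
Thus $P_0=\Pi Q$ maps into $E$ and satisfies $\|P_0f\|\le(1+6\varepsilon)\|f\|_L$, however large $\|\Pi\|$ may be.

By Lemma 1(ii), $|p_k(f_j)-\mathbf 1_{\{j=k\}}|\le2\delta\|w_k\|\le6\delta$. Since $|a_j(u)|\le2\|u\|$,
$$|p_k(T_0u)-a_k(u)|\le12n\delta\|u\|=12\varepsilon\|u\|.$$
For $k\in J_i$ we have $a_k(u)=2u_i$, so $\|QT_0u-u\|\le6\varepsilon\|u\|$. By (5) and (7),
$$\|P_0T_0u-u\|\le12\varepsilon\|u\|. \tag{8}$$

**Step 4: localization.** By (1), $P_0f=\int_Ff\,\Psi$ for some $\Psi\in C_c^\infty(F;E)$. Choose a finite set $Z\subset F$ and a Borel map $\pi:\operatorname{supp}\Psi\to Z$ such that
$$\sup_x\|\pi(x)-x\|\cdot\int_F\|\Psi\|\le\varepsilon.$$
For $g:Z\to\mathbb R$, put $P_1g=\int_{\operatorname{supp}\Psi}(g\circ\pi)\Psi$. Then
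$$\|P_1(f|_Z)-P_0f\|\le\varepsilon\|f\|_L\qquad(f\in\mathrm{Lip}(X)).$$
By McShane's theorem, each $g$ extends to $X$ with the same Lipschitz constant. Hence $\|P_1g\|\le(1+7\varepsilon)\|g\|_L$. By (5) and (8), $\|P_1(T_0u|_Z)-u\|\le15\varepsilon\|u\|$.

The functions $f_k$ are bounded. So we can choose $R$ with $Z\subset B(0,R)$ and $\|T_0u\|_\infty\le\varepsilon R\|u\|$ for all $u\in E$. Put
$$T_1u(x)=\min\{1,(2-\|x\|/R)_+\}\,T_0u(x).$$
This function agrees with $T_0u$ on $Z$, vanishes outside $B(0,2R)$, and has Lipschitz constant at most $(1+5\varepsilon)\|u\|$.

Divide both $T_1$ and $P_1$ by $1+7\varepsilon$. They become contractions, and the error becomes at most $15\varepsilon+14\varepsilon=29\varepsilon$. Finally, replace $Z$ by $Z/(2R)$ and transport both maps by the dilation $f\mapsto f(2R\,\cdot)/(2R)$, which preserves Lipschitz constants. ∎

## 4. Embedding an $\ell_\infty$-sum

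Let $M\subset X$ be large, with $\kappa=\operatorname{dens}M$. In case (b), translate so that $0\in M$ and replace $X$ by $\operatorname{span}M$. In both cases $\operatorname{span}M$ is dense in $X$, so $\operatorname{dens}X=\kappa$.

**Lemma 3.** *Let $|I|\le\kappa$. For each $i\in I$, let $Z_i\subset X$ be finite and let $\gamma_i>0$. There are pairwise disjoint balls $B(x_i,r_i)$ in $X$ and maps $\varphi_i:Z_i\to M$ such that*
$$\|\varphi_i(z)-x_i-r_iz\|\le\gamma_ir_i\qquad(z\in Z_i).$$

*Proof. Case (a).* Suppose $\operatorname{dist}(x,M)<C$ for all $x$. Then $\varphi_i$ exists whenever $r_i\ge C/\gamma_i$. So it suffices to find a disjoint family containing $\kappa$ balls of radius $n$ for every $n\in\mathbb N$.

A maximal $\frac12$-separated subset of the unit sphere has dense span by Riesz's lemma, so it has cardinality $\kappa$. Dilating it by $4n$ shows that every ball of radius $5n$ contains $\kappa$ disjoint balls of radius $n$. Apply this inside a sequence of disjoint balls of radii $5n$, $n\in\mathbb N$.

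*Case (b).* We first find $\kappa$ disjoint balls centred in $M$. Let $D_n$ be a maximal $\frac1n$-separated subset of $M\cap B(0,1)$. The union of the $D_n$ has dense span in $X$, so $\sum_n|D_n|=\kappa$.

Along a segment in $M\cap B(0,1)$, choose points $y_n$ and numbers $0<\tau_n<1$ such that the balls $B(y_n,3\tau_n)$ are disjoint. The balls
$$B\Big((1-\tau_n)y_n+\tau_ny,\ \frac{\tau_n}{2n}\Big),\qquad n\in\mathbb N,\ y\in D_n,$$
are then pairwise disjoint and centred in $M$. Assign a different one to each $i\in I$.

Fix $i$, with assigned ball $B(c,r)$. The set $Z_i$ lies in the span of finitely many points $v_1,\dots,v_l\in M$. The set $\operatorname{conv}\{0,v_1,\dots,v_l\}\subset M$ has nonempty interior in that span. It therefore contains $y+\alpha Z_i$ for some $y$ and some $\alpha>0$.

For small $t>0$, put $x_i=(1-t)c+ty$ and $r_i=t\alpha$. Then $B(x_i,r_i)\subset B(c,r)$, and $x_i+r_iZ_i\subset M$ by convexity. Take $\varphi_i(z)=x_i+r_iz$. ∎

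**Proposition 4.** *Let $(E_i)_{i\in I}$ be finite-dimensional spaces with $|I|\le\kappa$, and let $\varepsilon_i>0$. Put $W=(\bigoplus_{i\in I}E_i)_{\ell_\infty}$. There are linear contractions $T:W\to\mathrm{Lip}_0(M)$ and $P:\mathrm{Lip}_0(M)\to W$ such that*
$$\|(PTu)_i-u_i\|\le\varepsilon_i\|u_i\|\qquad(u\in W,\ i\in I).$$
*Each coordinate of $Pf$ depends only on the values of $f$ on a fixed finite set.*

*Proof.* Apply Proposition 2 to $E_i$ with error $\varepsilon_i/3$, obtaining $Z_i,T_i,P_i$. Choose $0<\gamma_i<\frac12$ such that
$$2\gamma_i\le\frac{\varepsilon_i}3\|z-z'\|\qquad\text{for all distinct }z,z'\in Z_i. \tag{9}$$
Take $B_i=B(x_i,r_i)$ and $\varphi_i$ from Lemma 3.

For $u\in W$, put
$$g_i(x)=r_i\,(T_iu_i)\Big(\frac{x-x_i}{r_i}\Big),\qquad Tu=\sum_ig_i\big|_M.$$
Each $g_i$ is $\|u\|$-Lipschitz on $X$ and vanishes outside $B_i$. Suppose $x\in B_i$ and $y\in B_j$ with $i\ne j$. By connectedness, the segment $[x,y]$ contains a point $p$ outside both balls. Hence
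$$|g_i(x)-g_j(y)|\le\|u\|\big(\|x-p\|+\|p-y\|\big)=\|u\|\|x-y\|.$$
For any other pair of points, the sum agrees at both points with a single $g_i$. Thus $\|T\|\le1$.

Put $\psi_i=(\varphi_i-x_i)/r_i$, so that $\|\psi_i(z)-z\|\le\gamma_i$. By (9), $\psi_i$ is $(1+\varepsilon_i/3)$-Lipschitz. Therefore
$$(Pf)_i=(1+\varepsilon_i/3)^{-1}P_i\big(r_i^{-1}f\circ\varphi_i\big)$$
defines a contraction. It is well defined on $\mathrm{Lip}_0(M)$ because $P_i$ vanishes on constants.

Since $Z_i\subset B(0,\frac12)$ and $\gamma_i<\frac12$, we have $\varphi_i(Z_i)\subset B_i$. Hence $r_i^{-1}(Tu)\circ\varphi_i=(T_iu_i)\circ\psi_i$. This differs from $T_iu_i|_{Z_i}$ by at most $\gamma_i\|u_i\|$ at each point. By (9), the difference has Lipschitz constant at most $\varepsilon_i\|u_i\|/3$. Consequently
$$\|P_i((T_iu_i)\circ\psi_i)-u_i\|\le\tfrac23\varepsilon_i\|u_i\|.$$
Dividing by $1+\varepsilon_i/3$ adds at most $\varepsilon_i\|u_i\|/3$ to the error. ∎

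## 5. Proofs of the theorems

We first record the generalized-limit step. Let $Y\ne\{0\}$ be a Banach space with $\operatorname{dens}Y\le\kappa$, and fix a dense subset of cardinality at most $\kappa$. Let $I$ be the family of its nonempty finite subsets, so $|I|\le\kappa$. Put
$$Y_i=\operatorname{span}i,\qquad W_Y=\Big(\bigoplus_{i\in I}Y_i^*\Big)_{\ell_\infty}.$$
Let $\mathcal U$ be an ultrafilter on $I$ containing all the sets $\{j:j\supset i\}$. Define $R:Y^*\to W_Y$ and $\Lambda:W_Y\to Y^*$ by
$$Ry^*=(y^*|_{Y_i})_i,\qquad(\Lambda u)(y)=\lim_{\mathcal U}u_i(y).$$
The limit is defined for $y$ in the dense subspace $\bigcup_iY_i$, and $\Lambda u$ extends to $Y$ by continuity. We have
$$\|R\|\le1,\qquad\|\Lambda u\|\le\lim_{\mathcal U}\|u_i\|,\qquad\Lambda R=\mathrm{Id}_{Y^*}. \tag{10}$$

**Proof of Theorem B.** Apply Proposition 4 with $E_i=Y_i^*$ and $\varepsilon_i=1/|i|$. Since $\lim_{\mathcal U}\varepsilon_i=0$, (10) gives $\Lambda PT=\Lambda$. Hence
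$$(\Lambda P)(TR)=\mathrm{Id}_{Y^*}.$$
Both factors are contractions. So $TR$ is an isometric embedding, and $TR\Lambda P$ is a norm-one projection onto its range.

By Enflo [9], there is a separable reflexive space without the approximation property. It is the dual of a separable space, so it embeds complementably in $\mathrm{Lip}_0(M)$. The approximation property passes to complemented subspaces, so $\mathrm{Lip}_0(M)$ fails it. ∎

**Proof of Theorem A.** The space $U_\kappa$ is the dual of $(\bigoplus_{\kappa\times\mathbb N}G_n^*)_{\ell_1}$, which has density $\kappa$. By Theorem B, $U_\kappa$ embeds complementably in $\mathrm{Lip}_0(M)$.

Conversely, apply (10) to $Y=\mathcal F(M)$, which has density at most $\kappa$. It shows that $\mathrm{Lip}_0(M)$ embeds complementably in $W_Y$. Each of the at most $\kappa$ summands of $W_Y$ is 2-isomorphic to some $G_n$. So $W_Y$ embeds complementably in $U_\kappa$.

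Pełczyński's decomposition method [15] says that two spaces which embed complementably in each other are isomorphic, provided one of them is isomorphic to its countable $\ell_\infty$-sum. The space $U_\kappa$ has this property. Hence $\mathrm{Lip}_0(M)\simeq U_\kappa$.

It remains to see that the density is an invariant. Suppose $\mathrm{Lip}_0(M)\simeq\mathrm{Lip}_0(M')$, and let $\kappa'=\operatorname{dens}M'$. Then $c_0(\kappa)\subset U_\kappa$ embeds in $\mathcal F(M')^*$. So some family of at most $\kappa'$ functionals separates the points of $c_0(\kappa)$. These functionals are countably supported elements of $\ell_1(\kappa)$, and their supports must cover $\kappa$. Thus $\kappa\le\kappa'$, and equality follows by symmetry. ∎

**Proof of Theorem C.** Let $G$ be finite-dimensional, and choose $0<\eta<1$ with $(1-\eta)^{-1}\le1+\varepsilon$. Apply Proposition 4 to the single space $G^*$ with error $\eta$.

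Since $P$ uses finitely many function values, $P=J^*$ for a contraction $J:G\to\mathcal F(M)$. The range of $J$ consists of finitely supported measures of total mass zero. Put $S=T^*|_{\mathcal F(M)}$. Then $\|S\|\le1$ and $\|SJ-\mathrm{Id}_G\|\le\eta$. So $J$ has distortion at most $(1-\eta)^{-1}$, and $J(SJ)^{-1}S$ is a projection onto $J(G)$ of norm at most $(1-\eta)^{-1}$.

Taking $G=\ell_\infty^n$ for all $n$ shows that $\mathcal F(M)$ has no finite cotype.

An $n$-point metric space with $n\ge2$ embeds isometrically in $\ell_\infty^n$. Applying $J$ gives measures $\nu_1,\dots,\nu_n$ of total mass zero. With $\mu=\sum_j|\nu_j|$, the measures $(\mu+\nu_j)/\mu(M)$ are probabilities. By Kantorovich–Rubinstein duality, their Wasserstein-1 distances are $\|\nu_j-\nu_k\|_{\mathcal F(M)}/\mu(M)$. This gives the required embedding. ∎

## 6. Finite dimensions

The space $\ell_1^n$ embeds isometrically in $\ell_\infty^{2^{n-1}}$. Proposition 2 and the duality argument above therefore show that $\mathcal F(\mathbb R^d)$, for any norm on $\mathbb R^d$, contains almost isometric copies of $\ell_\infty^n$ whenever $d\ge2^{n-1}-n+1$. In particular, free spaces over Euclidean spaces satisfy no cotype inequality uniformly in the dimension.

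The construction uses one dimension for each equation defining $E$. It does not decide Bourgain's cotype question for a fixed $\mathbb R^d$. Nor does it decide whether the spaces $\mathrm{Lip}_0(\mathbb R^d)$, $d\ge2$, are isomorphic to each other or to $\mathrm{Lip}_0(\ell_2)$; see [1].
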